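\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{main_theorem}{Theorem}
\newtheorem{main_corollary}[main_theorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\o{\omega}
\def\e{\varepsilon}
\def\ddbar{i\partial\bar\partial}
\def\cH{\mathcal H}
\def\cE{\mathcal E^2}
\def\cD{\mathcal D}
\def\cC{\mathcal C}
\def\cJ{\mathcal J}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ca}{Ca}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{The Calabi Flow on the Mabuchi Completion and\\ Jumping of the Complex Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
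\maketitle

\begin{abstract}
The Calabi flow on a compact K\"ahler manifold $(X,\o)$ can become singular in finite time, but it continues as a gradient flow in the Mabuchi completion $\cE(X,\o)$. We study this weak flow in classes that need not contain an extremal metric. Suppose that some minimizing sequence of the Calabi energy converges, after diffeomorphisms, to a compact K\"ahler manifold $Y$. We prove that the weak flow from every initial K\"ahler metric is then eventually smooth and converges to $Y$. This is the convergence predicted by Donaldson when the complex structure jumps. It holds in all dimensions and it implies that $Y$ is unique. In an arbitrary class we prove that the flow follows the optimal destabilizing ray uniformly on $X$, up to a sublinear error. For polarized manifolds this produces a canonical filtration of the section ring.
\end{abstract}

\section{Introduction}

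Let $(X^n,\o)$ be a connected compact K\"ahler manifold. The K\"ahler metrics in the class of $\o$ are the forms $\o_u=\o+\ddbar u$, where $u$ ranges over
$$\cH=\{u\in C^\infty(X)\ |\ \o_u>0\}.$$
We divide all forms of top degree by the volume of the class, so that $\o_u^n$ is a probability measure. Let $S_u$ be the scalar curvature of $\o_u$ and $\bar S$ its average. Calabi \cite{ca} proposed to minimize the energy $\Ca(u)=\int_X(S_u-\bar S)^2\o_u^n$ by means of the flow
\begin{equation}\label{flow}
\dot u_t=S_{u_t}-\bar S.
\end{equation}
The critical points of $\Ca$ are the extremal metrics. Many classes contain none, and Donaldson \cite{do2} predicted that the flow then changes the complex structure in the limit. Our main theorem proves the predicted convergence whenever the expected limit is a compact manifold. Darvas' description of the metric completion of $\cH$ \cite{d1} is needed both to state and to prove it.

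\subsection{Background}

Let $d$ be the length metric of the Mabuchi norm $\|\xi\|_u^2=\int_X\xi^2\o_u^n$. By \cite{d1}, the completion of $(\cH,d)$ is the finite energy class $\cE=\cE(X,\o)$, and this is a CAT(0) space. Equation \eqref{flow} is the gradient flow of the K-energy $K$, which is convex and lower semicontinuous on $\cE$ \cite{bb,bdl}. Consequently there is a semigroup of contractions
$$\Phi_t:\cE\to\cE,\qquad t\geq0,$$
which agrees with \eqref{flow} as long as a smooth solution exists \cite{st,bdl}. It is called the weak Calabi flow. One cannot do without it, since a recent preprint \cite{oa} constructs a smooth solution on $\mathbb{CP}^{10}$ that becomes singular in finite time.

Donaldson listed four possible behaviors as $t\to\infty$ (see \cite{do2} and \cite[Conjecture 1.1]{lwz1}). In the first two, the flow approaches a metric of constant scalar curvature (cscK), or an extremal metric, on $X$ itself. In the third, it converges after diffeomorphisms to an extremal metric on a different complex manifold. In the fourth there is no smooth limit, but one should still be able to extract an algebraic degeneration of $X$ from the flow.

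Chen and He \cite{ch} proved convergence for initial metrics near a cscK metric. Chen and Sun \cite{cs} did so for K\"ahler structures near a cscK structure, allowing the complex structure to jump. For general initial metrics, He \cite{he} assumes a Ricci bound, and Li, Wang and Zheng \cite{lwz1} assume that the flow is smooth for all time and, if $n>2$, that its scalar curvature is bounded. The latter authors also showed that, in certain classes on surfaces, the limit does not depend on the initial metric \cite{lwz2}. The asymptotics of the weak flow have been described in the metric sense by Berman, Darvas and Lu \cite{bdl} and by Xia \cite{x}.

\subsection{The Main Result}

Let $J_X$ be the complex structure of $X$. We say that K\"ahler metrics $\o_j$ on $X$ \emph{converge to} a compact K\"ahler manifold $(Y,\o_Y)$ if there are diffeomorphisms $\phi_j:Y\to X$ with
$$\phi_j^*J_X\to J_Y,\qquad \phi_j^*\o_j\to\o_Y\qquad\text{in }C^\infty.$$
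By the Arzel\`a--Ascoli theorem, a sequence has at most one limit up to holomorphic isometry. If moreover $\o_j=\o_{u_j}$ and $\Ca(u_j)\to\inf_{\cH}\Ca$, we call $(Y,\o_Y)$ a \emph{minimizing limit} of $(X,[\o])$. A limit with constant scalar curvature is automatically minimizing. As initial data we allow
$$\cD=\{u\in\cE\ |\ \o_u^n\text{ has a density in }L^p(\o^n)\text{ for some }p>1\}\supset\cH.$$

\begin{main_theorem}[Theorem \ref{conv}]\label{main}
Suppose $(X,[\o])$ has a minimizing limit $(Y,\o_Y)$. Then $\o_Y$ is extremal, and for every $u\in\cD$ there is a time after which $\Phi_tu$ is a smooth solution of \eqref{flow}. As $t\to\infty$, the metrics $\o_{\Phi_tu}$ converge to $(Y,\o_Y)$.

Conversely, suppose that $u\in\cD$, that $t_j\to\infty$, that $\Phi_{t_j}u\in\cH$, and that these metrics converge to a compact K\"ahler manifold. Then this manifold is a minimizing limit.
\end{main_theorem}

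Thus the hypothesis is necessary as well as sufficient. The class need not be rational, no curvature bound or symmetry is assumed, and the flow may pass through singularities before it becomes smooth.

The theorem gives analogues, for the Calabi energy, of the uniqueness theorem of Ness and of the Kempf--Ness description of a quotient.

\begin{main_corollary}[Corollary \ref{ness}]\label{mainness}
\textup{(i)} A K\"ahler class has at most one minimizing limit, up to holomorphic isometry.

\textup{(ii)} On a compact symplectic manifold $(M,\o)$, the compatible complex structures $J$ for which $(M,J,[\o])$ has a cscK limit form a $C^\infty$-open subset of all compatible complex structures. The limit depends continuously on $J$.
\end{main_corollary}

For cscK limits of polarized manifolds, uniqueness is a theorem of Chen and Sun \cite{cs}; see also \cite{dn} for the resulting moduli space. Part (i) also covers transcendental classes and K-unstable manifolds.

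A minimizing limit can often be read off from a degeneration.

\begin{main_corollary}[Corollary \ref{families}]\label{mainfam}
Suppose $[\o]=2\pi c_1(L)$, and $(X,L)$ has a test configuration whose central fibre $(X_0,L_0)$ is smooth and has an extremal metric $\o_0\in2\pi c_1(L_0)$. Assume either that $\o_0$ is cscK, or that the Donaldson--Futaki invariant is negative and the $\mathbb C^*$-action on $X_0$ is generated by a multiple of the extremal vector field. Then for every $u\in\cD$ the flow $\Phi_tu$ is eventually smooth and converges to $(X_0,\o_0)$.
\end{main_corollary}

The first alternative covers Tian's deformations of the Mukai--Umemura threefold (see \cite{cs}), and also projectivizations of semistable bundles over curves. The second covers projectivizations of unstable bundles of rank two over curves, in classes with small fibres (see \cite{rt,tf}).

\subsection{Further Results}

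The proof of Theorem \ref{main} rests on an a priori estimate that holds in every K\"ahler class. Although \eqref{flow} has no maximum principle, an $L^p$ norm of the volume form is almost monotone along it. As a consequence, the Mabuchi distance controls the uniform norm along the flow.

\begin{main_theorem}[Theorem \ref{harnack}]\label{mainharnack}
For $u\in\cD$ there are $p>1$ and $C>0$ such that $u_t=\Phi_tu$ satisfies
$$\|u_t\|_{L^\infty}+\log\big\|\o_{u_t}^n/\o^n\big\|_{L^p}\leq C\big(1+d(0,u_t)\big),\qquad t\geq0.$$
\end{main_theorem}

By \cite{k2}, the potentials are therefore uniformly H\"older continuous on bounded time intervals, including the singular times.

We turn to the fourth case of Donaldson's list. Let $\sigma$ be the infimum over $\cE$ of the metric slope of $K$. It is known that $\sigma^2=\inf_{\cH}\Ca$ \cite{hi,lw}. If $\sigma>0$, there is a unique geodesic ray $t\mapsto\ell_t$ from $0$ of speed $\sigma$ with $K(\ell_t)/t\to-\sigma^2$. This is the optimal destabilizing ray of Xia \cite{x}. If $\sigma=0$ we put $\ell_t=0$.

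\begin{main_theorem}[Theorem \ref{ray}]\label{mainray}
In every K\"ahler class, $\|\Phi_tu-\ell_t\|_{L^\infty}=o(t)$ for every $u\in\cD$.
\end{main_theorem}

Uniform control, in contrast with control in $d$, determines the growth of each holomorphic section.

\begin{main_corollary}[Corollary \ref{filtration}]\label{mainfil}
Suppose $\o$ is the curvature of a Hermitian line bundle $L$, and let $u\in\cD$. For every nonzero $s\in H^0(X,L^m)$ the limit
$$\lambda(s)=-\lim_{t\to\infty}\frac1t\log\sup_X|s|^2e^{-m\Phi_tu}$$
exists and is independent of $u$. These numbers define a multiplicative, linearly bounded filtration of the section ring. For every $\e>0$ there is an $m$ such that, for a basis $\{s_j\}$ of $H^0(X,L^m)$ adapted to the filtration,
$$\limsup_{t\to\infty}\frac1t\Big\|\Phi_tu-\frac1m\log\sum_je^{t\lambda(s_j)}|s_j|^2\Big\|_{L^\infty}\leq\e.$$
\end{main_corollary}

\paragraph{Methods and earlier ideas.} We study the functional $G(u)=\int_Xe^{qf}\o_u^n$, where $f=\log(\o_u^n/\o^n)-Au$. The function $f$ is familiar from the estimates of Chen and Cheng \cite{cc}. We bound the derivative of $G$ along \eqref{flow} by combining the Chern--Lu formula with a weighted Bochner formula, of the kind used for Sobolev inequalities on K\"ahler manifolds \cite{bm}. As $G$ is geodesically convex, the bound passes to the weak flow, in the spirit of the flow interchange method \cite{mms}. Next we prove that a weak flow with bounded $G$ is smooth once it is $d$-close to a smooth potential. This argument is related to the determining modes of Foias and Prodi \cite{fp}. Both results are then applied with a background metric that itself moves along the flow.

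One convergent flow is obtained by the {\L}ojasiewicz method of \cite{cs,sw}. We pass from it to all other flows along a path of initial data, as in \cite{tz,lwz1}.

\paragraph{Possible future directions.} When the limit is singular or collapsed, Theorem \ref{mainray} describes the potentials only. We do not prove convergence of the metrics in that case. Nor do we prove that the filtration of Corollary \ref{mainfil} gives a destabilizing test configuration at a finite level $m$. So the fourth case of Donaldson's conjecture is settled only in part.

\paragraph{Organization.} Section 2 contains preliminary material. In Section 3 we study $G$, and in Section 4 we prove Theorem \ref{mainharnack}. Theorem \ref{main} and its corollaries are proved in Sections 5--7. Theorem \ref{mainray} and Corollary \ref{mainfil} are proved in Section 8, which depends only on Sections 2--4.

\section{Preliminaries}

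We write $\Delta_u=\tr_{\o_u}\ddbar$ and $S_u=\tr_{\o_u}\Ric(\o_u)$. For $u\in\cD$ we put $\o_u^n=e^{F_u}\o^n$. The $L^p$ norms and $\Vol$ refer to $\o^n$. By Ko{\l}odziej \cite{k1,k2}, every probability density in $L^p$, $p>1$, equals $e^{F_u}$ for a continuous $u$, unique up to a constant. Moreover, a bound on $\|e^{F_u}\|_{L^p}$ gives a H\"older bound on $u-\sup u$.

\subsection{Geodesics and Distances in $\cE$}

For bounded $u,v\in\cE$, let $\xi(v,u)$ be the initial velocity of the geodesic from $v$ to $u$, parametrized by $[0,1]$. With $h=u-v$, put
\begin{equation}\label{Idef}
I(u,v)=\int_Xh(\o_v^n-\o_u^n)=\sum_{j=0}^{n-1}\int_Xi\partial h\wedge\bar\partial h\wedge\o_u^j\wedge\o_v^{n-1-j}.
\end{equation}
The functional $I$ is $d$-continuous, and it satisfies the triangle inequality up to a factor depending only on $n$ \cite{bbegz,d2}. By \cite[Theorem 3]{d2},
\begin{equation}\label{dcomp}
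\int_Xh^2(\o_u^n+\o_v^n)\leq C_n\,d(u,v)^2.
\end{equation}

Let $AM$ be the Aubin--Mabuchi energy. Suppose $v\in\cH$, and write $\xi=\xi(v,u)$. Then
$$\inf h\leq\xi\leq h,\qquad\|\xi\|_v=d(u,v),\qquad\int_X\xi\,\o_v^n=AM(u)-AM(v).$$
For smooth $u$ this is due to Chen \cite{c}, and for bounded $u$ it follows by decreasing approximation \cite[Section 6]{d1}. Since $AM(u)-AM(v)\geq\int_Xh\,\o_u^n$, we get
\begin{equation}\label{xiI}
0\leq\int_X(h-\xi)\o_v^n\leq I(u,v).
\end{equation}
As $0\leq h-\xi\leq2\|h\|_{L^\infty}$, it follows that
\begin{equation}\label{dupper}
d(u,v)^2\leq2\int_Xh^2\o_v^n+4\|h\|_{L^\infty}I(u,v).
\end{equation}
For $v\in\cH$ and bounded $u,u'$, we also have \cite[Theorem 3.1]{dl}
\begin{equation}\label{loglip}
\|\xi(v,u)-\xi(v,u')\|_v\leq d(u,u').
\end{equation}

Any two points of $\cH$ are joined by an $\e$-geodesic, that is, a smooth path in $\cH$ with
\begin{equation}\label{epsgeod}
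\big(\ddot u_t-|\partial\dot u_t|^2_{\o_{u_t}}\big)\o_{u_t}^n=\e\,\o^n.
\end{equation}
As $\e\to0$, these paths converge to the geodesic in $C^1([0,1]\times X)$ \cite{c}.

\subsection{The Weak Calabi Flow}

We normalize $K(0)=0$. For $v\in\cH$, $u\in\cD$ and $h=u-v$, the Chen--Tian formula reads
\begin{equation}\label{chentian}
K(u)-K(v)=\int_X\log\frac{\o_u^n}{\o_v^n}\,\o_u^n+\bar S\big(AM(u)-AM(v)\big)-\sum_{j=0}^{n-1}\int_Xh\Ric(\o_v)\wedge\o_u^j\wedge\o_v^{n-1-j}.
\end{equation}

The following facts are in \cite{ba,bdl,x}. For $\tau>0$ and $v\in\cE$, the functional $K+d(\cdot,v)^2/2\tau$ has a unique minimizer $W_\tau v$. The map $W_\tau$ does not increase distances, and $\Phi_tv=\lim_mW_{t/m}^mv$. The K-energy is nonincreasing along $u_t=\Phi_tu$, and
\begin{equation}\label{evi}
d(u_t,v)^2-d(u_s,v)^2\leq2(t-s)\big(K(v)-K(u_t)\big),\qquad0\leq s<t.
\end{equation}
The slope
$$|\partial K|(u)=\sup_{v\neq u}\frac{(K(u)-K(v))_+}{d(u,v)}$$
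equals $\Ca(u)^{1/2}$ for $u\in\cH$. For almost every $t$, the curve $u_t$ has speed $|\partial K|(u_t)$, and $K(u_t)$ has derivative $-|\partial K|(u_t)^2$. By \cite[Theorem 1.1]{x},
\begin{equation}\label{slope}
|\partial K|(u_t)\searrow\sigma=\inf_{\cE}|\partial K|.
\end{equation}
Since $K\geq-\Ca(0)^{1/2}d(0,\cdot)$, we have $d(0,W_\tau0)\leq2\tau\Ca(0)^{1/2}$. Hence
\begin{equation}\label{drift}
d(0,W_\tau^ju)\leq d(0,u)+2j\tau\Ca(0)^{1/2}.
\end{equation}

We will use a recent regularity theorem of Li and Wang.

\begin{theorem}[{\cite[Section 2]{lw}}]\label{resolvent}
Let $v\in\cH$ and $u=W_\tau v$. Then $u\in C^{4,\alpha}$ for all $\alpha<1$, the form $\o_u$ is positive, and
$$\xi(u,v)=-\tau(S_u-\bar S).$$
If $u_j\in\cH$ converge to $u$ in $C^4$, then $\xi(u_j,v)\to\xi(u,v)$ uniformly.
\end{theorem}

In \cite{lw} the solution of this equation is shown to minimize $K+d(\cdot,v)^2/2\tau$ among classical potentials. It equals $W_\tau v$ because every point of $\cE$ is a limit of points of $\cH$ along which $K$ converges \cite[Theorem 1.2]{bdl}.

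\subsection{Locally Uniform Constants and Short Time Estimates}

We will need to vary the background structure $(J_X,\o)$. We call a constant \emph{locally uniform} if every K\"ahler structure on a given smooth manifold has a $C^\infty$-neighborhood, in the space of K\"ahler structures, on which one value of the constant works.

Nearby structures have nearby holomorphic charts of a fixed size \cite{nw}. Hence the constants in the Sobolev and elliptic estimates are locally uniform. So are the constants $C,\alpha>0$ in the following inequalities, for $\o$-plurisubharmonic functions $u$ and Borel sets $E$:
\begin{equation}\label{skoda}
\sup u\leq\int_Xu\,\o^n+C,\qquad\int_Xe^{\alpha(\sup u-u)}\o^n\leq C,\qquad\Vol(E)\leq Ce^{-\alpha\Capa(E)^{-1/n}}.
\end{equation}
Here $\Capa(E)=\sup\int_E\o_\psi^n$, over all $\o$-plurisubharmonic $\psi$ with $0\leq\psi\leq1$. The first two inequalities are proved in a finite atlas, and the third follows from the second \cite{gz}. By \eqref{dcomp}, we get $\sup u\leq C(1+d(0,u))$.

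Fix $k=n+7$, so that $H^k\subset C^6$, and write $\|v\|_l=\|(1-\Delta_0)^{l/2}v\|_{L^2}$.

\begin{lemma}\label{short}
There are locally uniform constants $\delta_0,C_*>0$ with the following properties.

\textup{(i)} If $\|v\|_k\leq\delta_0$, then $\o/2\leq\o_v\leq2\o$. If $\|v\|_k^2+C_*T\leq\delta_0^2$, then $\Phi_tv$ is a smooth solution of \eqref{flow} for $0<t\leq T$, and $\|\Phi_tv\|_k^2\leq\|v\|_k^2+C_*t$.

\textup{(ii)} For $0<s\leq t\leq T$, each derivative of a local potential of $\o_{\Phi_tv}$ in the holomorphic charts is bounded in terms of $s$ and its order. These bounds are locally uniform, with the same neighborhood for all orders. If $v=0$ and the background runs through a smoothly convergent sequence, one may take $s=0$.
\end{lemma}

\begin{proof}
A solution exists for a short time, is smooth for $t>0$, and continues as long as $\|v_t\|_k\leq\delta_0$ \cite[Section 3]{ch}. Suppose first that $v$ is smooth. We have
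$$S_v=S_0-\Delta_0^2v-\langle\Ric(\o),\ddbar v\rangle+R(v),$$
where $R$ is a smooth function of the $4$-jet of $v$ that vanishes to second order at $0$. Moser's inequalities give $\|R(v)\|_{k-2}\leq C\|v\|_k\|v\|_{k+2}$. Therefore
$$\frac d{dt}\|v_t\|_k^2\leq-\|v_t\|_{k+2}^2+C\|v_t\|_k\|v_t\|_{k+2}^2+C(1+\|v_t\|_k^2)\leq C_*$$
if $\delta_0$ is small. For general $v$, we approximate in $H^k$ and use the contraction property. This proves (i).

A local potential of $\o_{v_t}$ is bounded in $C^6$. It solves a uniformly parabolic quasilinear equation which does not involve the background metric. So (ii) follows from the parabolic Schauder estimates.
\end{proof}

\subsection{Two Estimates for the Monge--Amp\`ere Equation}

The first estimate is Ko{\l}odziej's capacity argument \cite{k1}, in a form similar to that of \cite{bl}.

\begin{lemma}\label{volume}
Let $p>1$. There are locally uniform $c,N>0$ with the following property. Suppose $\|e^{F_u}\|_{L^p}\leq M$, suppose $v\in\cH$ has $\o_v\geq\o/2$, and put $h=u-v$. Then
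$$\Vol\{h<\inf h+s\}\geq c\,(s/M)^N,\qquad0<s\leq1.$$
\end{lemma}

\begin{proof}
Let $E_a=\{h<\inf h+a\}$, and let $p'$ be conjugate to $p$. Let $\psi$ be as in the definition of capacity, and let $0<t\leq1/2$. Then $\o_{v+t\psi}\geq t\o_\psi$, and the set $\{h<\inf h+a+t\psi\}$ lies between $E_a$ and $E_{a+t}$. The comparison principle gives
$$t^n\Capa(E_a)\leq\int_{E_{a+t}}\o_u^n\leq M\Vol(E_{a+t})^{1/p'}.$$
By \eqref{skoda}, $\Vol\leq C\Capa^{2p'}$. So the numbers $V_j=\Vol(E_{s(1+2^{-j})/2})$ satisfy
$$V_{j+1}\leq Bb^jV_j^2,\qquad B=C(Ms^{-n})^{2p'},\quad b=2^{2np'}.$$
If $V_0\leq1/(Bb)$, induction gives $V_j\leq b^{-j}V_0$. Then $h\geq\inf h+s/2$ almost everywhere, which is impossible as $h$ is continuous. Hence $V_0>1/(Bb)$.
\end{proof}

Taking $v=0$ and $s=1$, and using the second inequality in \eqref{skoda}, we obtain
\begin{equation}\label{logosc}
\osc u\leq C\big(1+\log\|e^{F_u}\|_{L^p}\big).
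\end{equation}
In the second estimate the coefficient of the logarithm is arbitrarily small. The proof uses an auxiliary Monge--Amp\`ere equation, as in Ko{\l}odziej's work on stability.

\begin{lemma}\label{logstab}
Let $p>1$ and $\eta>0$. There is a locally uniform $C_\eta$ such that, for $u\in\cD$ with $e^{F_u}\in L^p$ and for bounded $v\in\cE$,
$$\sup_X(v-u)\leq\eta\log\|e^{F_u}\|_{L^p}+C_\eta\Big(1+\int_X(v-u)_+\,\o_u^n\Big).$$
\end{lemma}

\begin{proof}
Fix $0<\theta<1/2$, and put
$$s=1+(2/\theta)^n\int_X(v-u)_+\,\o_u^n,\qquad E=\{u<v-s\}.$$
Then $\int_E\o_u^n\leq(\theta/2)^n$. So for a suitable $c\in[0,1]$ we can solve
$$\o_\psi^n=(2/\theta)^n\mathbf 1_E\,\o_u^n+c\,\o^n,\qquad\sup\psi=\inf u.$$
Let $\phi=(1-\theta)(v-s)+\theta\psi$. As $\psi\leq u$, we have $\{u<\phi\}\subset E$. By the comparison principle,
$$2^n\int_{\{u<\phi\}}\o_u^n\leq\int_{\{u<\phi\}}\o_\phi^n\leq\int_{\{u<\phi\}}\o_u^n.$$
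These integrals therefore vanish, and the domination principle gives $u\geq\phi$. It follows that
$$(1-\theta)(v-s-u)\leq\theta(u-\psi)\leq\theta(\osc u+\osc\psi)\leq C\theta\log\|e^{F_u}\|_{L^p}+C_\theta,$$
where we used \eqref{logosc} for $u$ and $\psi$. Now choose $\theta$ with $2C\theta\leq\eta$.
\end{proof}

\section{The Functional $G$}

Fix $0<q<1/(n+1)$. For large $A$, the form
$$\chi=\Ric(\o)+A\o$$
is K\"ahler, with bisectional curvature $O(1/A)$. We fix a locally uniform $A>0$ for which this curvature is at most $q$. Define
$$f=F_u-Au,\qquad w=e^{qf},\qquad G(u)=\int_Xw\,\o_u^n=\int_Xe^{(1+q)F_u-qAu}\o^n.$$
If $u\in\cE$ and $\o_u^n$ has no density, we set $G(u)=\infty$. Thus $G(0)=1$, and $G(u)<\infty$ exactly when $e^{F_u}\in L^{1+q}$. From the bound on $\sup u$, and from Lemma \ref{logstab} with $v=0$, we get for every $\eta>0$
\begin{align}
\log\|e^{F_u}\|_{L^{1+q}}&\leq\log G(u)+C\big(1+d(0,u)\big),\label{GLp}\\
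\|u\|_{L^\infty}&\leq\eta\log G(u)+C_\eta\big(1+d(0,u)\big).\label{Gsup}
\end{align}

\begin{lemma}\label{lsc}
The functional $G$ is lower semicontinuous on $\cE$. If $G(u)<\infty$, there are $u_j\in\cH$ with $d(u_j,u)\to0$ and $G(u_j)\to G(u)$.
\end{lemma}

\begin{proof}
Suppose $d(u_j,u)\to0$ and $G(u_j)$ is bounded. By \eqref{GLp} and the H\"older estimate, $u_j\to u$ uniformly. Hence $e^{F_{u_j}}\to e^{F_u}$ weakly in $L^{1+q}$, and $G(u)\leq\liminf G(u_j)$.

For the second statement, approximate $e^{F_u}$ in $L^{1+q}$ by smooth positive probability densities. Yau's theorem gives corresponding potentials $u_j\in\cH$, which we normalize by $\sup u_j=\sup u$. By the H\"older estimate and uniqueness, $u_j\to u$ uniformly.
\end{proof}

In the computations of this section $u\in\cH$. All norms and covariant derivatives refer to $\o_u$, and indices refer to a unitary frame. We abbreviate
$$\Delta=\Delta_u,\qquad\Ric=\Ric(\o_u),\qquad[\phi]=\int_X\phi\,w\,\o_u^n.$$
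The first variation of $G$ is
\begin{equation}\label{dG}
dG_u(\xi)=\int_X\xi\big((1+q)\Delta w-qAw\big)\o_u^n.
\end{equation}
Put $\rho=\Ric+A\o_u$, $r=\tr\rho=S_u+nA$ and $T=\tr\chi$. Then
\begin{equation}\label{ddf}
\ddbar f=\chi-\rho,\qquad\Delta f=T-r.
\end{equation}

\begin{proposition}\label{bochner}
There are locally uniform $C_0,c_0>0$ such that, for all $u\in\cH$,
$$dG_u(S_u-\bar S)\leq C_0G(u)-c_0[r^2].$$
\end{proposition}

\begin{proof}
Let $\Gamma=i\partial f\wedge\bar\partial f$. For a closed real $(1,1)$-form $\beta$, integration by parts gives $\int(\tr\beta)\Delta w\,\o_u^n=\int\langle\beta,\ddbar w\rangle\o_u^n$. By \eqref{ddf}, this says that
\begin{equation}\label{closed}
Z_\beta:=\frac1q\int_X(\tr\beta)\Delta w\,\o_u^n=\big[(\tr\beta)(T-r+q|\partial f|^2)\big]=\big[\langle\beta,\chi-\rho+q\Gamma\rangle\big].
\end{equation}
Taking $\beta=\o_u$, we get $[T+q|\partial f|^2]=[r]$. We will bound $Z_\rho$ by computing two squares.

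First let $P_{jl}=f_{jl}+qf_jf_l=w_{jl}/(qw)$. Then
$$[|P|^2]=\frac1q\int_Xf_{jl}w_{\bar j\bar l}\,\o_u^n+\int_Xf_jf_lw_{\bar j\bar l}\,\o_u^n.$$
We integrate both terms by parts, using $f_{jl\bar l}=(\Delta f)_j+\Ric_{j\bar l}f_l$. The first becomes
$$\big[\Delta f(\Delta f+q|\partial f|^2)\big]-\big[\langle\Ric,\Gamma\rangle\big],$$
and the second becomes $-q\big[\langle\ddbar f,\Gamma\rangle+|\partial f|^2\Delta f\big]$. By \eqref{ddf} and \eqref{closed} with $\beta=\chi$,
\begin{equation}\label{Psq}
[|P|^2]=[(T-r)^2]-Z_\chi+[\langle\chi,\chi-\rho\rangle]-(1-q)[\langle\rho,\Gamma\rangle]+A[|\partial f|^2].
\end{equation}

Next let $z:(X,\o_u)\to(X,\chi)$ be the identity map, and let $z_j$ and $z_{jl}=z_{lj}$ be its covariant derivatives. Their values are measured with $\chi$. Thus $\langle z_j,z_l\rangle=\chi_{j\bar l}$ and $\langle z_{jl},z_j\rangle=T_l$. The Chern--Lu formula is
$$\Delta T=|z_{jl}|^2+\langle\Ric,\chi\rangle-\mathcal R,\qquad\mathcal R=\sum_{j,l}R^\chi(z_j,\bar z_j,z_l,\bar z_l)\leq qT^2.$$
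The tensor $Q_{jl}=z_{jl}+q(f_jz_l+f_lz_j)$ satisfies
$$|Q|^2=|z_{jl}|^2+4q\operatorname{Re}(T_lf_{\bar l})+2q^2\big(T|\partial f|^2+\langle\chi,\Gamma\rangle\big).$$
We integrate against $w\,\o_u^n$. The three terms give, respectively,
$$qZ_\chi-[\langle\rho,\chi\rangle]+A[T]+[\mathcal R],\qquad-4qZ_\chi,\qquad2q\big(2Z_\chi-[T(T-r)]-[\langle\chi,\chi-\rho\rangle]\big).$$
Therefore
\begin{equation}\label{Qsq}
\frac1q[|Q|^2]=Z_\chi-2[T(T-r)]-2[\langle\chi,\chi-\rho\rangle]-\frac1q[\langle\rho,\chi\rangle]+\frac Aq[T]+\frac1q[\mathcal R].
\end{equation}

When we add \eqref{Psq} and \eqref{Qsq}, the term $Z_\chi$ cancels. By \eqref{closed} we have $[\langle\rho,\chi+q\Gamma\rangle]=Z_\rho+[|\rho|^2]$, and we arrive at the identity
\begin{equation}\label{key}
\Big[|P|^2+\frac1q|Q|^2+|\chi|^2+T^2-\frac1q\mathcal R\Big]=[r^2]-\frac{1-q}q\big(Z_\rho+[|\rho|^2]\big)+\frac Aq[r].
\end{equation}
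The left side is nonnegative, and $|\rho|^2\geq r^2/n$. Hence
$$Z_\rho\leq-\Big(\frac1n-\frac q{1-q}\Big)[r^2]+\frac A{1-q}[r].$$
The number in parentheses is positive because $q<1/(n+1)$. Finally, by \eqref{dG},
$$dG_u(S_u-\bar S)=q(1+q)Z_\rho-qA[r]+qA(\bar S+nA)G(u).$$
The terms containing $[r]$ are absorbed using $[r]^2\leq G(u)[r^2]$.
\end{proof}

Our next result says that $\log G$ is geodesically convex.

\begin{proposition}\label{convex}
For $u,v\in\cH$ we have
\begin{equation}\label{subgrad}
\log G(v)\geq\log G(u)+\frac{dG_u(\xi(u,v))}{G(u)},\qquad G(v)\geq G(u)+dG_u(\xi(u,v)).
\end{equation}
Moreover, $\log G$ is convex along every geodesic of $\cE$.
\end{proposition}

\begin{proof}
We compute along an $\e$-geodesic. Put $\xi=\dot u$ and $c=\dot\xi-|\partial\xi|^2=\e e^{-F}$, and let $D=\partial_t-\xi_{\bar j}\partial_j$. For any function $\phi$,
$$\frac d{dt}\int_X\phi\,\o_u^n=\int_XD\phi\,\o_u^n=\int_X\bar D\phi\,\o_u^n.$$
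So $G'=q[Df]$ and $G''=q[\bar DDf]+q^2[|Df|^2]$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{logG2}
(\log G)''\geq q[\bar DDf]/G.
\end{equation}

Applying $\bar D$ to the coefficient $g^{j\bar l}\xi_{\bar l}$ of $D$ gives $c_{\bar j}$. Hence
$$\bar DDf=\ddot f-2\operatorname{Re}(\xi_{\bar j}\dot f_j)+f_{j\bar l}\xi_{\bar j}\xi_l-c_{\bar j}f_j.$$
We have $\dot f=\Delta\xi-A\xi$ and $\ddot f=\Delta\dot\xi-|\xi_{j\bar l}|^2-A\dot\xi$. We substitute $\dot\xi=c+|\partial\xi|^2$, and use \eqref{ddf} together with Bochner's formula
$$\Delta|\partial\xi|^2=|\xi_{jl}|^2+|\xi_{j\bar l}|^2+2\operatorname{Re}\big(\xi_{\bar j}(\Delta\xi)_j\big)+\Ric_{j\bar l}\xi_{\bar j}\xi_l.$$
The result is
$$\bar DDf=|\xi_{jl}|^2+\chi_{j\bar l}\xi_{\bar j}\xi_l+\Delta c-c_{\bar j}f_j-Ac.$$
The first two terms are nonnegative. Since $c_{\bar j}=-cF_{\bar j}$, two integrations by parts give
\begin{align*}
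[\Delta c-c_{\bar j}f_j]&=(1+q)\big[c|\partial F|^2-AcF_{\bar j}u_j\big],\\
(1-q)[cF_{\bar j}u_j]&=[c\Delta u]-qA[c|\partial u|^2]\leq n[c].
\end{align*}
Therefore $[\bar DDf]\geq-C[c]$.

The $\e$-geodesics are uniformly bounded and $\int e^F\o^n=1$. So Jensen's inequality gives $[c]=\e\int w\,\o^n\leq C\e$ and $G\geq1/C$. By \eqref{logG2}, we get $(\log G)''\geq-C\e$.

Letting $\e\to0$, we obtain the first inequality in \eqref{subgrad}. The second follows from $e^x\geq1+x$. By Lemma \ref{lsc}, we also obtain the convexity inequality along geodesics with endpoints in $\cH$. It extends to arbitrary endpoints by the same lemma, since geodesics in a CAT(0) space depend continuously on their endpoints.
\end{proof}

Convexity forces the good term in Proposition \ref{bochner} to dominate when $G$ is large. This will allow us to change the background metric repeatedly without loss.

\begin{corollary}\label{damping}
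For every $B>0$ there is a locally uniform $C_B$ such that, for all $u\in\cH$,
$$dG_u(S_u-\bar S)\leq-BG(u)+e^{C_B(1+d(0,u))}.$$
\end{corollary}

\begin{proof}
Let $\xi=\xi(u,0)$ and $L=\|u\|_{L^\infty}$, so that $|\xi|\leq L$. By \eqref{ddf}, $\Delta w\geq-qw|r|$. Hence
$$-\int_X\xi\,\Delta w\,\o_u^n=-\int_X(\xi+L)\Delta w\,\o_u^n\leq2qL[|r|].$$
Now \eqref{subgrad} with $v=0$ gives
\begin{equation}\label{lowerdiss}
\log G(u)\leq CL\Big(1+\big([r^2]/G(u)\big)^{1/2}\Big).
\end{equation}

Let $C_\eta$ be as in \eqref{Gsup}, and suppose that $\log G(u)\geq\eta^{-1}C_\eta(1+d(0,u))$. Then $L\leq2\eta\log G(u)$. If $\eta$ is small enough, \eqref{lowerdiss} implies $c_0[r^2]\geq(B+C_0)G(u)$, and so $dG_u(S_u-\bar S)\leq-BG(u)$.

In the opposite case, $(B+C_0)G(u)\leq e^{C_B(1+d(0,u))}$ for a suitable $C_B$, and Proposition \ref{bochner} gives the result.
\end{proof}

\section{Volume Forms Along the Weak Flow}

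We now transfer the estimates of the previous section to $\Phi_t$.

\begin{theorem}\label{apriori}
Suppose $G(u)<\infty$. Then $G(\Phi_tu)\leq e^{C_0t}G(u)$ for all $t\geq0$. For every $B>0$ there is a locally uniform $C_B$ such that
\begin{equation}\label{contract}
G(\Phi_1u)\leq e^{-B}G(u)+e^{C_B(1+d(0,u))}.
\end{equation}
\end{theorem}

\begin{proof}
Let $v\in\cH$ and $v'=W_\tau v$. The inequalities of Proposition \ref{bochner}, Corollary \ref{damping} and \eqref{subgrad} involve at most four derivatives of the potential. By Theorem \ref{resolvent} and approximation in $C^4$, they hold at $v'$. Thus
$$G(v')-G(v)\leq-dG_{v'}(\xi(v',v))=\tau\,dG_{v'}(S_{v'}-\bar S).$$
For $\tau<1/C_0$ this gives
$$(1-C_0\tau)G(W_\tau v)\leq G(v),\qquad(1+B\tau)G(W_\tau v)\leq G(v)+\tau e^{C_B(1+d(0,W_\tau v))}.$$
By Lemma \ref{lsc} and the continuity of $W_\tau$, both inequalities hold whenever $G(v)<\infty$. We iterate the first $m$ times with $\tau=t/m$. We iterate the second $m$ times with $\tau=1/m$, using \eqref{drift}. Letting $m\to\infty$, we conclude by lower semicontinuity.
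\end{proof}

\begin{theorem}\label{harnack}
Let $u\in\cD$, choose $q$ so small that $G(u)<\infty$, and put $u_t=\Phi_tu$. Then there is a constant $C$ such that
$$\|u_t\|_{L^\infty}+\log\|e^{F_{u_t}}\|_{L^{1+q}}\leq C\big(1+d(0,u_t)\big),\qquad t\geq0.$$
\end{theorem}

\begin{proof}
Let $s\leq t$. As $K(u_t)\leq K(u_s)$, inequality \eqref{evi} on $[0,s]$ with $v=u_t$ gives $d(u_s,u_t)\leq d(u_0,u_t)$. Hence $d(0,u_s)\leq2d(0,u_t)+d(0,u_0)$. Iterating \eqref{contract} with $B=1$, and using the first part of Theorem \ref{apriori} on the last interval, we get $\log G(u_t)\leq C(1+d(0,u_t))$. Now apply \eqref{GLp} and \eqref{Gsup}.
\end{proof}

\section{Regularity Near a Smooth Potential}

In this section we show that a weak flow with bounded $G$ becomes smooth if it comes close to $\cH$. The first step is a strengthening of the contraction property.

\begin{lemma}\label{relative}
Let $v_t$, $0\leq t\leq\tau\leq1$, be a smooth solution of \eqref{flow} with $\|v_t\|_k\leq\delta_0$. Let $u_t=\Phi_tu_0$ with $u_0\in\cD$, and suppose $|u_t-v_t|\leq1$. Then, with a locally uniform $C$,
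$$\int_0^\tau I(u_t,v_t)\,dt\leq C\,d(u_0,v_0)^2.$$
\end{lemma}

\begin{proof}
By Theorem \ref{apriori}, $u_t\in\cD$. For the moment write $u=u_t$, $v=v_t$, $h=u-v$ and $I=I(u,v)$. Put
$$\mathcal B_t=K(u)-K(v)+\int_X\xi(v,u)(S_v-\bar S)\o_v^n.$$
Integration by parts gives
$$\int_Xh\Ric(\o_v)\wedge(\o_u^j-\o_v^j)\wedge\o_v^{n-1-j}=-\sum_{l<j}\int_Xi\partial h\wedge\bar\partial h\wedge\Ric(\o_v)\wedge\o_u^l\wedge\o_v^{n-2-l}.$$
As $\Ric(\o_v)$ is bounded, \eqref{Idef} shows that this is $O(I)$. So the last sum in \eqref{chentian} equals $\int hS_v\o_v^n+O(I)$. Together with \eqref{xiI}, this yields
$$\mathcal B_t\geq\int_X\log\frac{\o_u^n}{\o_v^n}\,\o_u^n-C_1I.$$
For any bounded $\phi$, the integral is at least $\int\phi\,\o_u^n-\int(e^\phi-1)\o_v^n$. Taking $\phi=-(C_1+1)h$ and using \eqref{dcomp}, we get
\begin{equation}\label{coercive}
\mathcal B_t\geq I-\int_X(e^\phi-1-\phi)\o_v^n\geq I-C\,d(u,v)^2.
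\end{equation}

Now let $s<t$. By \eqref{loglip},
$$d(u_t,v_t)^2-d(u_t,v_s)^2\leq2\int_X\xi(v_t,u_t)\,\xi(v_t,v_s)\,\o_{v_t}^n.$$
We have $|\xi(v_t,u_t)|\leq1$. By \eqref{xiI}, $\xi(v_t,v_s)=-(t-s)(S_{v_t}-\bar S)+O((t-s)^2)$ in $L^1$. Adding \eqref{evi} with $v=v_s$, we find
$$d(u_t,v_t)^2-d(u_s,v_s)^2\leq-2(t-s)\mathcal B_t+O((t-s)^2).$$
We insert \eqref{coercive} and sum over finer and finer partitions of $[0,\tau]$. Since $I(u_t,v_t)$ is continuous in $t$ and $d(u_t,v_t)\leq d(u_0,v_0)$, the lemma follows.
\end{proof}

Put $t_0=\min\{1,\delta_0^2/(2C_*)\}$.

\begin{theorem}\label{epsreg}
For every $M$ there is a locally uniform $\e>0$ with the following property. If $G(u)\leq M$ and $d(0,u)\leq\e$, then $\|\Phi_{t_*}u\|_k\leq\delta_0/2$ for some $t_*\leq t_0/2$. In particular, near $t=t_0$ the curve $\Phi_tu$ is a smooth solution of \eqref{flow}, and it satisfies the bounds of Lemma \ref{short}.
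\end{theorem}

\begin{proof}
Let $u_t=\Phi_tu$ and $\e\leq1$. By Theorem \ref{apriori}, \eqref{drift} and \eqref{GLp}, the norm $\|e^{F_{u_t}}\|_{L^{1+q}}$ is bounded for $t\leq1$.

We first claim that there is $\gamma\in(0,1/2]$ such that
\begin{equation}\label{holder}
\|u_t-v\|_{L^\infty}\leq C\,d(u_t,v)^\gamma
\end{equation}
whenever $t\leq1$, $v\in\cH$, $\|v\|_k\leq\delta_0$ and $d(u_t,v)$ is small. Let $h=u_t-v$. By \eqref{dcomp}, $\|h\|_{L^2}\leq Cd(u_t,v)$. If $\inf h<0$, Lemma \ref{volume} with $s=\min\{1,-\inf h/2\}$ gives $s^{N+2}\leq C\|h\|_{L^2}^2$. As $\Delta_0h\geq-2n$, the mean value inequality gives $\sup h\leq C(R^{-n}\|h\|_{L^2}+R^2)$ for all small $R>0$. These two estimates prove \eqref{holder}.

Put $a=\min\{\gamma/2,1/(2k)\}$ and $\e_j=2^{-j}\e$. Starting from $s_0=0$ and $v^0=0$, we will construct times $s_j$ and potentials $v^j\in\cH$ such that
\begin{equation}\label{induction}
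d(u_{s_j},v^j)\leq\e_j,\qquad0\leq s_{j+1}-s_j\leq\e_j^a,\qquad\|v^{j+1}\|_k\leq\|v^j\|_k+C\e_j^{a/2}.
\end{equation}
Here $C$ is independent of $j$ and $\e$. If $\e$ is small, it follows at each stage that $s_j+\e_j^a\leq t_0/2$ and $\|v^j\|_k\leq\delta_0/2$.

Suppose $s_j$ and $v^j$ are given. By Lemma \ref{short}, the contraction property and \eqref{holder}, we may apply Lemma \ref{relative} to the flows starting at $u_{s_j}$ and $v^j$, with $\tau=\e_j^a$. So there is $s\in[0,\e_j^a]$ such that $u'=u_{s_j+s}$ and $v=\Phi_sv^j$ satisfy
$$d(u',v)\leq\e_j,\qquad I(u',v)\leq C\e_j^{2-a},\qquad\|v\|_k\leq\|v^j\|_k+C\e_j^{a/2}.$$
Let $h=u'-v$. Let $\Pi$ be the projection onto the eigenfunctions of $-\Delta_0$ with eigenvalue at most $\e_j^{-2a}$. We set
$$s_{j+1}=s_j+s,\qquad v^{j+1}=v+\Pi h.$$
Then $\|\Pi h\|_k\leq C\e_j^{1-ak}\leq C\e_j^{1/2}$. This gives the last inequality in \eqref{induction}, and shows that $v^{j+1}\in\cH$.

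By \eqref{Idef}, $\|\partial h\|_{L^2}^2\leq C\e_j^{2-a}$. Using also \eqref{holder}, we see that $h'=h-\Pi h=u'-v^{j+1}$ satisfies
$$\|h'\|_{L^2}^2\leq\e_j^{2a}\|\partial h\|_{L^2}^2\leq C\e_j^{2+a},\qquad\|h'\|_{L^\infty}\leq C\e_j^{2a}.$$
Moreover $I(v,v^{j+1})\leq C\|\partial\Pi h\|_{L^2}^2\leq C\e_j^{2-a}$, and hence $I(u',v^{j+1})\leq C\e_j^{2-a}$. Now \eqref{dupper} gives
$$d(u',v^{j+1})^2\leq C\e_j^{2+a}\leq\e_{j+1}^2$$
if $\e$ is small. This completes the induction.

Let $t_*=\lim s_j$. Then $v^j\to u_{t_*}$ with respect to $d$, hence in $L^2$. It follows that $\|u_{t_*}\|_k\leq\delta_0/2$.
\end{proof}

\section{The Smooth Flow Near a Minimizing Limit}

In this section we produce convergent flows from special initial data. The argument follows Chen and Sun \cite{cs}, who treat cscK limits.

Let $(M,\o)$ be a compact symplectic manifold, and let $\cJ$ be its space of compatible almost complex structures, with the $L^2$ metric. Let $s(J)$ be the Hermitian scalar curvature, normalized to agree with $S$ when $J$ is integrable. Put
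$$\cC(J)=\int_M(s(J)-\bar S)^2\o^n.$$
We use the following facts from \cite{do1,do2}. The adjoint of the linearization of $s$ is a constant multiple of $h\mapsto J\mathcal L_{X_h}J$, where $X_h$ is the Hamiltonian field of $h$. In particular, an integrable $J$ is critical for $\cC$ exactly when it is extremal. Moser's isotopy transforms a smooth Calabi flow into a path of integrable structures in $\cJ$ with $\dot J=-c\nabla\cC(J)$, for a fixed $c>0$.

\begin{lemma}\label{loj}
Let $J_0\in\cJ$ be integrable and extremal, and fix an integer $m>n$. There are $\theta\in(0,1)$, $C$, $N$ and a $C^N$-neighborhood $U$ of $J_0$ such that every integrable $J\in U$ satisfies
$$|\cC(J)-\cC(J_0)|^\theta\leq C\|\nabla\cC(J)\|_{H^m}.$$
\end{lemma}

\begin{proof}
Write the elements of $\cJ$ as $J_a=J_0e^a$, where $a$ is a symmetric endomorphism that anticommutes with $J_0$. Let $\mathcal Ph=J_0^{-1}\mathcal L_{X_h}J_0$, let $\mathcal N$ denote the Nijenhuis tensor, and let $\nabla^0$ be the connection of $(J_0,\o)$. Consider
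$$\mathcal F(a)=\cC(J_a)+\|\nabla^0\mathcal N(J_a)\|_{L^2}^2+\|\mathcal P^*a\|_{L^2}^2.$$
Its $L^2$ gradient is a real analytic map $H^{m+4}\to H^m$ that vanishes at $0$.

Identify $a$ with a symmetric tensor $a_{\bar j\bar l}$. Up to constant factors, the linearization of $s$ and the operator $\mathcal P^*$ are the real and imaginary parts of $a_{\bar j\bar l,jl}$. The linearization of $\mathcal N$ is a multiple of $a_{\bar j\bar l,\bar p}-a_{\bar j\bar p,\bar l}$. Suppose that all three symbols annihilate $a$ at a covector $\zeta\neq0$. The third forces $a_{\bar j\bar l}=b\,\bar\zeta_j\bar\zeta_l$ with $b\in\mathbb C$, and then the first two force $b=0$.

So the Hessian of $\mathcal F$ at $0$ is a self-adjoint elliptic operator of order four. It is therefore Fredholm of index zero. For an analytic gradient map with such a Hessian, the {\L}ojasiewicz--Simon inequality \cite[Theorem 2]{fm} states that
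$$|\mathcal F(a)-\mathcal F(0)|^\theta\leq C\|\nabla\mathcal F(a)\|_{H^m}$$
for $a$ small in $H^{m+4}$. If $J_a$ is integrable and $\mathcal P^*a=0$, the last two terms of $\mathcal F$ vanish at $a$, together with their gradients. This proves the lemma for such $J_a$.

It remains to arrange that $\mathcal P^*a=0$. For small $h\in H^{m+6}$, let $\phi_h$ be the symplectomorphism with generating function $h$ in a Weinstein chart. Write $\phi_h^*J=J_{a(h,J)}$. For large $N$, the map $(h,J)\mapsto\mathcal P^*a(h,J)$ is $C^1$ from $H^{m+6}\times C^N$ to $H^{m+2}\cap(\ker\mathcal P)^\perp$. Its derivative in $h$ at $(0,J_0)$ is the elliptic operator $\pm\mathcal P^*\mathcal P$, which is invertible on $(\ker\mathcal P)^\perp$. By the implicit function theorem, for each $J$ near $J_0$ there is a small $h$ with $\mathcal P^*a(h,J)=0$. As $\cC$ is invariant under symplectomorphisms, we are done.
\end{proof}

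\begin{proposition}\label{stable}
Let $J_j\to J_0$ be a smoothly convergent sequence of integrable elements of $\cJ$. Suppose that every K\"ahler metric on $(M,J_j)$ in the class $[\o]$ has Calabi energy at least $\cC(J_0)$. Then $J_0$ is extremal. For large $j$, the Calabi flow starting at $(M,J_j,\o)$ is smooth for all time and converges to a K\"ahler manifold $(M,J_j',\o)$. Moreover $\cC(J_j')=\cC(J_0)$, and $J_j'\to J_0$ smoothly.
\end{proposition}

\begin{proof}
Let $J(t)$ be the transformed flow starting at $J_j$. Put
$$e(t)=\cC(J(t))-\cC(J_0)\geq0,\qquad y(t)=\|\nabla\cC(J(t))\|_{L^2}.$$
Then $\dot e=-cy^2$, and $e(0)\to0$ as $j\to\infty$. By Lemma \ref{short}, the flow exists on $[0,t_0]$, and there $y^2$ has a Lipschitz bound independent of $j$. Since $c\int_0^{t_0}y^2\,dt\leq e(0)$, we get $y(0)\to0$. Hence $J_0$ is extremal.

Let $U$ be as in Lemma \ref{loj}. Increasing $N$ and shrinking $U$, we may assume that the constants of Lemma \ref{short} are valid on $U$. Let $[0,T)$ be the largest interval on which the flow is smooth and $J(t)\in U$. On this interval, all covariant derivatives of the curvature are bounded independently of $j$ and $t$. For $t\geq t_0$ this follows from Lemma \ref{short} with background $J(t-t_0)$, and for $t\leq t_0$ from the last statement of that lemma.

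Let $g_t$ be the metric defined by $J(t)$. By interpolation, for every $l$ and every $\beta\in(0,1)$,
$$\|\dot J\|_{C^l(g_t)}\leq C_{l,\beta}\,y^\beta.$$
Lemma \ref{loj} then gives $e^\theta\leq Cy^\beta$. Choose $\beta$ so that $\theta'=\theta(2-\beta)/\beta<1$. As long as $e>0$,
$$y^\beta=y^2y^{\beta-2}\leq-C\,\dot e\,e^{-\theta'}.$$
If $e$ vanishes at some time, the path is constant afterwards. In either case
$$\int_0^Ty^\beta\,dt\leq Ce(0)^{1-\theta'}.$$

In the norms of the fixed metric we have
$$\|\dot J\|_{C^l}\leq C(1+\|J\|_{C^l})\|\dot J\|_{C^l(g_t)},$$
where $C$ depends on $\|J\|_{C^{l-1}}$. By Gronwall's inequality and induction on $l$, it follows that $\int_0^T\|\dot J\|_{C^l}\,dt\leq C_le(0)^{1-\theta'}$ for every $l$.

For large $j$, the path therefore stays away from the boundary of $U$, and $T=\infty$ by Lemma \ref{short}. The same estimate shows that $J(t)$ converges smoothly to some $J_j'$, and that $J_j'\to J_0$. Finally $e(t)\to0$, because $e^\theta$ is decreasing and integrable.
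\end{proof}

\section{Convergence of the Weak Flow}

We now prove Theorem \ref{main}. We begin by applying the previous section to minimizing limits.

\begin{lemma}\label{start}
\textup{(i)} Suppose $u\in\cD$, $t_j\to\infty$ and $\Phi_{t_j}u\in\cH$. If these metrics converge to a compact K\"ahler manifold, then it is a minimizing limit.

\textup{(ii)} Let $(Y,\o_Y)$ be a minimizing limit. Then $\o_Y$ is extremal. Moreover, there are $v^j\in\cH$ whose Calabi flows are smooth for all time and converge to compact K\"ahler manifolds $Y_j$, with $Y_j\to Y$.
\end{lemma}

\begin{proof}
By \eqref{slope}, $\Ca(\Phi_{t_j}u)\to\sigma^2\leq\inf_{\cH}\Ca$. This proves (i).

For (ii), let $\o_j$ and $\phi_j$ be as in the definition of a minimizing limit. By the Hodge--Riemann relations, the $L^2$ norm of harmonic forms gives a norm on $H^2(X,\mathbb R)$ that is the same for all the metrics $\o_j$. Hence the maps $\phi_j^*:H^2(X,\mathbb R)\to H^2(Y,\mathbb R)$ are uniformly bounded. They preserve the integral lattices, so only finitely many of them occur. It follows that $[\phi_j^*\o_j]=[\o_Y]$ for large $j$. By Moser's argument we may assume that $\phi_j^*\o_j=\o_Y$. Now apply Proposition \ref{stable} to $J_j=\phi_j^*J_X$.
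\end{proof}

For a compact K\"ahler manifold $Y$, let $\mathcal A(Y)$ be the set of all $u\in\cD$ for which $\Phi_tu$ is a smooth solution for large $t$ and converges to $Y$. The point of the next result is that $\e$ does not depend on $v$.

\begin{proposition}\label{step}
Given $Y$ and $q$, there is $\e>0$ with the following property. If $v\in\mathcal A(Y)$, $G(u)<\infty$ and $d(u,v)\leq\e$, then $u\in\mathcal A(Y)$.
\end{proposition}

\begin{proof}
Let $u_t=\Phi_tu$ and $v_t=\Phi_tv$, so that $d(u_t,v_t)\leq\e\leq1$. The space $\cE$ and the flow do not depend on the choice of background metric in the class. For large $t$ we may thus use $\o_{v_t}$ as the background, with all locally uniform constants depending only on $Y$ and $q$. Denote the corresponding functional by
$$G_t(u')=\int_X\Big(\frac{\o_{u'}^n}{\o_{v_t}^n}\Big)^qe^{-qA(u'-v_t)}\o_{u'}^n.$$
The logarithm of the integrand has $t$-derivative $q\big(A(S_{v_t}-\bar S)-\Delta_{v_t}S_{v_t}\big)$. For large $t$, this is bounded in terms of $Y$ and $q$. Hence $G_{t+1}\leq C_1G_t$, with $C_1=C_1(Y,q)$.

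Choose $B$ with $C_1e^{-B}\leq1/2$. By \eqref{contract}, for large $t$,
$$G_{t+1}(u_{t+1})\leq\tfrac12G_t(u_t)+C_2,\qquad C_2=C_2(Y,q).$$
By Theorem \ref{apriori}, $G_t(u_t)$ is bounded on compact time intervals. So $G_t(u_t)\leq M:=2C_2+1$ for all sufficiently large $t$.

We take $\e$ from Theorem \ref{epsreg}, for this $M$ and for backgrounds near $Y$. It depends only on $Y$ and $q$. The theorem shows that $u_t$ is a smooth solution for all large $t$. It also shows that $\o_{u_{t+t_0}}\geq\o_{v_t}/2$, and that $u_{t+t_0}-v_t$ is bounded in every $C^l(\o_{v_t})$.

Hence every sequence of times tending to infinity has a subsequence along which $\o_{u_{t+t_0}}$ converges to $(Y,\o')$, where $\o'$ is a K\"ahler metric in the class $[\o_Y]$. By Lemma \ref{start}, both $\o_Y$ and $\o'$ are extremal. Extremal metrics in one class differ by an automorphism \cite[Theorem 1.3]{bb}. So every subsequential limit is holomorphically isometric to $(Y,\o_Y)$, and $u\in\mathcal A(Y)$.
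\end{proof}

The converse statement in Theorem \ref{main} is Lemma \ref{start}(i). Here is the direct one.

\begin{theorem}\label{conv}
If $(Y,\o_Y)$ is a minimizing limit of $(X,[\o])$, then $\o_Y$ is extremal and $\mathcal A(Y)=\cD$.
\end{theorem}

\begin{proof}
Let $v^j$ and $Y_j$ be given by Lemma \ref{start}, so that $v^j\in\mathcal A(Y_j)$. Fix $j$ and $u\in\cD$, and choose $q$ with $G(u)<\infty$. By Proposition \ref{convex}, $G$ is finite along the geodesic from $v^j$ to $u$. Divide this geodesic into finitely many segments of length at most $\e(Y_j,q)$. Applying Proposition \ref{step} to each segment in turn, we get $u\in\mathcal A(Y_j)$.

Thus $\mathcal A(Y_j)=\cD$ for every $j$. A flow has at most one limit, so all the $Y_j$ are holomorphically isometric. Since $Y_j\to Y$, they are holomorphically isometric to $Y$.
\end{proof}

\begin{corollary}\label{ness}
A K\"ahler class has at most one minimizing limit. Suppose that $J_j\to J$ are integrable elements of $\cJ$, and that $(M,J,[\o])$ has a cscK limit $Y$. Then for large $j$, $(M,J_j,[\o])$ has a cscK limit $Y_j$, and $Y_j\to Y$.
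\end{corollary}

\begin{proof}
By Theorem \ref{conv}, any minimizing limit is the limit of $\Phi_t0$. This proves uniqueness.

A K\"ahler potential for $(J,\o)$ is also one for $(J_j,\o)$ when $j$ is large, and the resulting structures converge. By a diagonal argument, there are K\"ahler metrics on $(M,J_j)$ in the class $[\o]$ that converge to $Y$ after diffeomorphisms. We can use here the diffeomorphisms that exhibit $Y$ as a limit of $(M,J,[\o])$. These pull $[\o]$ back to $[\o_Y]$, by the proof of Lemma \ref{start}. After Moser's isotopy, Proposition \ref{stable} applies, because $Y$ has zero Calabi energy.
\end{proof}

\begin{corollary}\label{families}
Under the hypotheses of Corollary \ref{mainfam}, we have $\mathcal A(X_0,\o_0)=\cD$.
\end{corollary}

\begin{proof}
The family is smoothly trivial near the central fibre. Extend a Hermitian metric on $L_0$ with curvature $\o_0$ smoothly to the total space. Its curvature on the nearby fibres gives metrics in $[\o]$ that converge to $(X_0,\o_0)$. It remains to check that this limit is minimizing. This is clear if $\o_0$ is cscK.

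In the other case, let $h$ be the Hamiltonian of the action with mean zero. It is a multiple of $S(\o_0)-\bar S$. As the Donaldson--Futaki invariant is negative, Donaldson's lower bound \cite{do3} gives
$$\inf_{\cH}\Ca^{1/2}\geq\frac{\big|\int_{X_0}h\,(S(\o_0)-\bar S)\,\o_0^n\big|}{\|h\|_{L^2(\o_0^n)}}=\|S(\o_0)-\bar S\|_{L^2(\o_0^n)}.$$
So the limit is minimizing, and Theorem \ref{conv} applies.
\end{proof}

\section{The Asymptotic Geodesic Ray}

In this last section the class $[\o]$ is arbitrary, and $\ell$ is the ray defined in the introduction. Recall that $d(0,\ell_t)=\sigma t$ and $K(\ell_t)=-\sigma^2t+o(t)$.

\begin{theorem}\label{ray}
If $u\in\cD$ and $u_t=\Phi_tu$, then $\|u_t-\ell_t\|_{L^\infty}=o(t)$.
\end{theorem}

\begin{proof}
We first recall the standard CAT(0) argument showing that
\begin{equation}\label{sublinear}
d(u_t,\ell_t)=o(t).
\end{equation}
By \eqref{slope}, $d(0,u_t)\leq\sigma t+o(t)$ and $K(u_t)=-\sigma^2t+o(t)$. This settles the case $\sigma=0$. Suppose $\sigma>0$, and let $m_t$ be the midpoint of $u_t$ and $\ell_t$. By convexity, $K(m_t)\leq-\sigma^2t+o(t)$. By the definition of $\sigma$, we have $K\geq-(\sigma+\eta)d(0,\cdot)-C_\eta$ for every $\eta>0$. Hence $d(0,m_t)\geq\sigma t-o(t)$. The CAT(0) inequality gives
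$$d(u_t,\ell_t)^2\leq2d(0,u_t)^2+2d(0,\ell_t)^2-4d(0,m_t)^2\leq o(t^2).$$

Choose $q$ with $G(u)<\infty$, and fix $s>0$. Consider the point with parameter $s/t$ on the geodesic from $0$ to $u_t$. Its distance from $\ell_s$ is at most $(s/t)\,d(u_t,\ell_t)$, so it converges to $\ell_s$ as $t\to\infty$. By Lemma \ref{lsc}, Proposition \ref{convex} and Theorem \ref{apriori},
$$\log G(\ell_s)\leq\liminf_{t\to\infty}\frac st\log G(u_t)\leq C_0s.$$
Together with \eqref{GLp} and Theorem \ref{harnack}, this shows that
\begin{equation}\label{linear}
\log\|e^{F_{\ell_t}}\|_{L^{1+q}}+\log\|e^{F_{u_t}}\|_{L^{1+q}}\leq C(1+t).
\end{equation}
We apply Lemma \ref{logstab} to $u_t$ and $\ell_t$ in both orders. By \eqref{dcomp}, for every $\eta>0$,
$$\|u_t-\ell_t\|_{L^\infty}\leq C\eta(1+t)+C_\eta\big(1+d(u_t,\ell_t)\big).$$
In view of \eqref{sublinear}, the theorem follows.
\end{proof}

Suppose now that $\o$ is the curvature of a Hermitian line bundle $L$. Thus $\frac1m\log|s|^2$ is $\o$-plurisubharmonic for $s\in H^0(X,L^m)$.

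\begin{corollary}\label{filtration}
The limits $\lambda(s)$ of Corollary \ref{mainfil} exist, are independent of $u\in\cD$, and define a multiplicative, linearly bounded filtration. For every $\e>0$ there is an $m$ such that, for an adapted basis $\{s_j\}$ of $H^0(X,L^m)$, the curve
$$b_t=\frac1m\log\sum_je^{t\lambda(s_j)}|s_j|^2$$
satisfies $\limsup_{t\to\infty}\|\Phi_tu-b_t\|_{L^\infty}/t\leq\e$.
\end{corollary}

\begin{proof}
By Theorem \ref{ray}, we may replace $\Phi_tu$ with $\ell_t$ throughout. Adding an affine function of $t$ to $\frac1m\log|s|^2$ gives a subgeodesic. By the comparison principle, it follows that
$$t\mapsto\sup_X\big(\log|s|^2-m\ell_t\big)$$
is convex. We have $\|\ell_t\|_{L^\infty}\leq C(1+t)$ by Theorems \ref{harnack} and \ref{ray}. So $\lambda(s)$ exists, $|\lambda(s)|\leq Cm$, and $b_t\leq\ell_t+O(1)$. The inequalities
$$\lambda(ss')\geq\lambda(s)+\lambda(s'),\qquad\lambda(s+s')\geq\min\{\lambda(s),\lambda(s')\}$$
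follow from the definition.

A ray along which $K$ has finite slope is maximal \cite[Theorem 1.1]{li}. By \cite[Sections 5--6]{bbj}, $\ell$ is therefore a decreasing limit of geodesic rays from $0$ associated with ample test configurations. Let $\ell'$ be one of these rays. For some $m$, some sections $s_i'\in H^0(X,L^m)$ and some weights $\mu_i$, we have
$$\ell'_t=\frac1m\log\sum_ie^{t\mu_i}|s_i'|^2+O(1).$$
Since $AM$ is affine along geodesics,
$$\int_X(\ell_t'-\ell_t)\o_{\ell_t}^n\leq(n+1)\,t\,\big(AM(\ell_1')-AM(\ell_1)\big).$$
The last factor can be made arbitrarily small. By Lemma \ref{logstab} and \eqref{linear}, we can thus choose $\ell'$ with $\ell_t'\leq\ell_t+\e t+O(1)$. Then $\lambda(s_i')\geq\mu_i-m\e$. Expanding each $s_i'$ in the adapted basis, we obtain
$$\ell_t\leq\ell_t'\leq b_t+\e t+O(1),$$
which finishes the proof.
\end{proof}

\end{document}
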